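# The space $H^\infty$ fails the approximation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Banach space $H^\infty$ of bounded analytic functions on the unit disc fails the approximation property, and even the compact approximation property. The same holds on every connected complex manifold that carries a nonconstant bounded holomorphic function. It also holds for the Sobolev spaces $W^{\ell,\infty}$ and for the space of Lipschitz functions in dimension at least two. The proof runs a stopping time approximation scheme on pairs of martingale paths and combines it with polynomial codes over finite fields.

## 1. Introduction

A Banach space $X$ has the *approximation property* (AP) if its identity operator can be approximated, uniformly on compact sets, by bounded operators of finite rank. If compact operators are allowed instead, one gets the weaker *compact approximation property* (CAP).

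### Previous results

Enflo [7] constructed the first space without the AP, and Szankowski [17] showed that $B(\ell_2)$ fails it. Whether $H^\infty=H^\infty(\mathbb D)$ has the AP has been asked since at least the 1970s; see [14, §1.e], [15] and [5]. The known partial results are positive.

- The disc algebra has a Schauder basis (Bočkarev [2]).
- BMO has the bounded approximation property (Jones [13]).
- $H^\infty$ has the AP "up to a logarithm" (Bourgain and Reinov [4, Theorem 9]). To my knowledge this is the strongest previous result.
- A local form of the AP holds over the nontrivial Gleason parts of $H^\infty$ (Brudnyi [5]).

Negative results are known for spaces of polynomials in infinitely many variables [6].

On the real-variable side, $BV(\mathbb R^m)$ has the bounded approximation property [1], and the predual of $\mathrm{Lip}_0(\mathbb R^m)$ has the metric approximation property [9]. Here $\mathrm{Lip}_0$ denotes the Lipschitz functions vanishing at a base point. There are compact metric spaces whose Lipschitz space fails the AP [10]. I know of no earlier result deciding the question for $\mathrm{Lip}_0(\mathbb R^m)$ or $W^{\ell,\infty}(\mathbb R^m)$ when $m\ge2$.

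### New results

Consider the following property of a Banach space $X$.

> $(\star)$ There is a sequence $(f_k)$ in $X$ such that
> $$\|f_k\|=O\Big(\frac{(\log\log k)^3}{\log k}\Big),\qquad\text{and}\qquad \sup_k\|f_k-Tf_k\|\ge1$$
> for every compact operator $T:X\to X$.

The set $\{f_k\}\cup\{0\}$ is compact, so a space with $(\star)$ fails both the CAP and the AP.

**Theorem A.** *The space $H^\infty(\mathbb D)$ satisfies $(\star)$, and hence fails the approximation property. The same is true of $H^\infty(O)$ for every connected complex manifold $O$ that carries a nonconstant bounded holomorphic function.*

This covers every bounded domain in $\mathbb C^m$.

**Theorem B.** *Let $m\ge2$ and $\ell\ge1$ be integers, and let $O\subset\mathbb R^m$ be open and nonempty. Then $W^{\ell,\infty}(O)$ and $\mathrm{Lip}_0(\mathbb R^m)$ satisfy $(\star)$, with real or complex scalars.*

A space has the *uniform approximation property* (UAP) if, for some constant $\lambda$ and some function $k(\cdot)$, every $n$-dimensional subspace is fixed pointwise by an operator of norm at most $\lambda$ and rank at most $k(n)$.

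**Corollary C.** *The bidual of the disc algebra fails the AP. The disc algebra, the space $L^1/H^1_0$, and the Lipschitz-free space over $\mathbb R^2$ fail the UAP.*

### The method

Hytönen and Rosén [12], following Varopoulos and Garnett, construct extensions of bounded variation in two steps. First they replace a martingale by a function that is constant between stopping times. This costs a small error and leaves only the jumps to be paid for. Then they repeat the construction on the remainder, so that the errors form a geometric series.

Our construction resembles this scheme, but works on *pairs* of paths $(x,y)$. An averaged trace is represented by a kernel $u_n(x,y)$, which is an average of $2^n$ terms stopped at the first time $\tau_n$ when the paths look different at resolution $n$. Up to a small error, these terms form a step function with a single jump, so $u_n=\tau_n+O(2^{-n})$. From this we obtain
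$$u_n=v_n+u_{n+1}+O(2^{-n}),$$
where $v_n$ pairs to zero with every operator on $H^\infty$, and the remainder $u_{n+1}$ has the same form as $u_n$. We need none of the estimates proved in [12].

The main new ingredient is the meaning of "look different". What is seen at level $n$ includes one Reed–Solomon symbol [16] of the entire past at level $n+1$, as in randomized equality testing. Between $\tau_{n+1}$ and $\tau_n$, the paths must therefore keep hitting a small predictable set, on which an analytic polynomial of mean zero can be close to $1$.

This definition was suggested by Vershik's nonstandard filtrations [18]. The use of averaged traces is Enflo's [7]. We also use Hardy martingales [8], lacunary substitution as in [3], and the idea of placing an $\ell_\infty$-sum inside $H^\infty$ [19]. The proofs of Theorems A and B rely only on textbook facts.

## 2. A criterion

Scalars are complex unless stated otherwise, and $\mathbb T$ is the unit circle. **The indices $n,L,M$ are always integers $\ge10$.** Put
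$$D_L=\{j2^{-L}:1\le j\le2^L\},\qquad \Omega_L=(\mathbb T^2)^{D_L}.$$
The group $\Omega_L$ carries Haar probability measure $dx$. We regard $t\in D_L$ as time and write $x_t=(\zeta_t(x),z_t(x))$.

A function on $\Omega_L$ is *$t$-predictable* if it is bounded, Borel, and depends only on $(x_s)_{s<t}$. Define
$$\mathcal G_L=\operatorname{span}\{b\,z_t^k\},\qquad \mathcal F_L=\operatorname{span}\{b\,\zeta_t^k\},$$
where $t\in D_L$, $k\ge1$, and $b$ is $t$-predictable. These are spaces of everywhere defined functions, with the supremum norm.

**Definition.** A Banach space $X$ has *property (P)* if the following holds for every choice of finite-dimensional subspaces $G_L\subset\mathcal G_L$. Let $\mathbf G$ be the space of bounded sequences $g=(g^L)_{L\ge10}$ with $g^L\in G_L$, normed by $\sup_L\|g^L\|_\infty$. Then there are linear operators
$$S:\mathbf G\to X,\qquad R_L:X\to C(\Omega_L),$$
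all of norm at most $2$, such that as $L\to\infty$:

- **(P1)** $\|R_LSg-g^L\|_{L^1(\Omega_L)}\to0$ for every $g\in\mathbf G$;
- **(P2)** $\int_{\Omega_L}F_L\cdot R_Lf\,dx\to0$ for every $f\in X$ and every uniformly bounded sequence $F_L\in\mathcal F_L$.

**Theorem 1.** *Property (P) implies $(\star)$.*

We prove this in Sections 3 and 4, and verify (P) in Sections 5 and 6.

## 3. The stopping time construction

### 3.1. Cells and peak polynomials

Divide $\mathbb T$ into $8^n$ equal half-open arcs, starting at $1$. A product of two such arcs is a *cell of level $n$*. There are $64^n$ of these cells, and the partition of $\mathbb T^2$ at level $n+1$ refines the one at level $n$.

**Lemma 2.** *Let $Z$ be a set of at most $2^{n+3}$ cells of level $n$. There is an analytic polynomial $\varphi$ of degree at most $2^{9n}$ such that $\varphi(0)=0$, $|\varphi|\le1$ on $\mathbb T$, and*
$$|\varphi(\zeta z)-1|\le2^{-n}\quad\text{whenever }(\zeta,z)\text{ lies in a cell of }Z.$$

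*Proof.* If $Z$ is empty, take $\varphi=0$. Otherwise put $r=|Z|$, $p=8^n$ and $\rho=1-1/p$. For each cell $a\in Z$, the products $\zeta z$ with $(\zeta,z)\in a$ lie within distance $2\pi/p$ of some point $\xi_a\in\mathbb T$. Set
$$H(\omega)=\frac1r\sum_{a\in Z}\frac{\xi_a+\rho\omega}{\xi_a-\rho\omega},\qquad \psi=\frac{H-1}{H+1}.$$
On $|\omega|<1/\rho$ we have $\operatorname{Re}H>0$, so $|\psi|<1$ there. Hence the Taylor coefficients satisfy $|\widehat\psi(k)|\le\rho^k$. Also $\psi(0)=0$.

If $\omega\in\mathbb T$ and $|\omega-\xi_a|\le2\pi/p$ for some $a\in Z$, then
$$\operatorname{Re}H(\omega)\ge\frac{1-\rho^2}{r|\xi_a-\rho\omega|^2}\ge\frac{p}{r(1+2\pi)^2}.$$
Therefore $|\psi(\omega)-1|=2/|H(\omega)+1|\le107r/p$.

Let $\varphi$ be the Fejér mean of $\psi|_{\mathbb T}$ of order $p^3$. Then $\varphi(0)=0$, and on $\mathbb T$ we have $|\varphi|\le1$ and
$$|\varphi-\psi|\le p^{-3}\sum_{k\ge1}k\rho^k\le1/p.$$
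Finally, $108r/p\le864\cdot4^{-n}\le2^{-n}$, because $n\ge10$. ∎

### 3.2. Colours

Identify the cells of level $n$, in any way, with the elements of the field $\Bbbk_n$ of order $64^n$. Write $a_n(x_t)\in\Bbbk_n$ for the cell containing $x_t$. Let $*$ be an extra symbol. The sets of *colours* and of *histories* are
$$\mathcal A_n=\Bbbk_n\times(\Bbbk_n\cup\{*\}),\qquad \Gamma_{n,t}=\mathcal A_n^{\{s\in D_n:\,s<t\}}\quad(t\in D_n).$$
For $t=2^{-n}$ there is exactly one history, the empty one.

Since $|\mathcal A_n|\le2^{12n+1}$, for $t\in D_n$ we have
$$|\Gamma_{n+1,t}|\le2^{(12n+13)2^{n+1}}\le|\Bbbk_n|^{2^{n+3}}.$$
For each $n$ and $t\in D_n$ we can therefore fix an injection $w\mapsto P_w$ from $\Gamma_{n+1,t}$ into the polynomials over $\Bbbk_n$ of degree less than $2^{n+3}$.

For distinct $w,w'\in\Gamma_{n+1,t}$, the set
$$Z(w,w')=\{a\in\Bbbk_n:P_w(a)=P_{w'}(a)\}$$
has fewer than $2^{n+3}$ elements. Let $\varphi_{w,w'}$ be the polynomial that Lemma 2 provides for this set. Put $\varphi_{w,w}=0$. None of these choices depends on $L$.

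Now let $x\in\Omega_L$. For $n\le L$ and $t\in D_n$ we define a colour $c_n(x,t)\in\mathcal A_n$, and with it the history
$$\gamma_n(x,t)=(c_n(x,s))_{s\in D_n,\ s<t}\in\Gamma_{n,t}.$$
The definition is by downward induction on $n$:
$$
\begin{aligned}
c_L(x,t)&=\big(a_L(x_t),\ *\big),\\
c_n(x,t)&=\big(a_n(x_t),\ P_{\gamma_{n+1}(x,t)}(a_n(x_t))\big)\qquad(n<L).
\end{aligned}\tag{1}
$$
By the same induction, $c_n(x,t)$ is a Borel function of $(x_s)_{s\le t}$. Consequently every function of $\gamma_n(x,t)$ is $t$-predictable.

### 3.3. Stopped kernels

Let $x\in\Omega_L$ and $y\in\Omega_M$, where $L$ and $M$ may differ. For $n\le\min(L,M)$, let $\tau_n=\tau_n(x,y)$ be the least $t\in D_n$ with $c_n(x,t)\ne c_n(y,t)$. Put $\tau_n=1$ if there is no such $t$. For $t\in D_n$ we then have
$$t\le\tau_n\iff\gamma_n(x,t)=\gamma_n(y,t).\tag{2}$$

Define
$$u_n(x,y)=2^{-n}\sum_{t\in D_n,\ t\le\tau_n}\overline{z_t(x)}\,z_t(y)\qquad(L,M\ge n),$$
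$$v_n(x,y)=2^{-n}\sum_{t\in D_n,\ t\le\tau_n}\varphi_{\gamma_{n+1}(x,t),\,\gamma_{n+1}(y,t)}\big(\zeta_t(x)\,z_t(y)\big)\qquad(L,M>n).$$
We also set $u_n(x,y)=0$ if $M<n\le L$, and $v_n(x,y)=0$ if $M\le n<L$.

**Proposition 3.** *For all $L>n$, all $M$, and all $x\in\Omega_L$, $y\in\Omega_M$,*
$$|u_n(x,y)-u_{n+1}(x,y)-v_n(x,y)|\le8\cdot2^{-n}.$$

*Proof.* If $M<n$, all three terms vanish.

If $M=n$, then $u_{n+1}=v_n=0$. Every level $n$ colour of $y$ contains $*$, and no level $n$ colour of $x$ does. Hence $\tau_n=2^{-n}$ and $|u_n|=2^{-n}$.

Now let $M>n$, so that the second line of (1) applies to both $x$ and $y$.

*Step 1: $u_n$ is close to $\tau_n$.* The sum defining $u_n$ has $2^n\tau_n$ terms. For $t<\tau_n$, the points $x_t$ and $y_t$ lie in the same cell of level $n$, so the corresponding term is within $2\pi8^{-n}\le2^{-n}$ of $1$. The last term is within $2$ of $1$. The same reasoning applies at level $n+1$. Thus
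$$|u_n-\tau_n|\le3\cdot2^{-n},\qquad|u_{n+1}-\tau_{n+1}|\le\tfrac32\cdot2^{-n}.\tag{3}$$

*Step 2: $\tau_{n+1}\le\tau_n$.* Let $t\in D_n$ with $t<\tau_{n+1}$. Then $\gamma_{n+1}(x,t)=\gamma_{n+1}(y,t)$ and $a_{n+1}(x_t)=a_{n+1}(y_t)$. The second equality implies $a_n(x_t)=a_n(y_t)$. By (1), $c_n(x,t)=c_n(y,t)$. So the level $n$ colours cannot differ before time $\tau_{n+1}$.

*Step 3: $v_n$ is close to $\tau_n-\tau_{n+1}$.* By (2) and the convention $\varphi_{w,w}=0$, only the times $t\in D_n$ with $\tau_{n+1}<t\le\tau_n$ contribute to $v_n$. By Step 2, the number of these times differs from $2^n(\tau_n-\tau_{n+1})$ by at most $1/2$.

Suppose that $\tau_{n+1}<t<\tau_n$. The histories $w=\gamma_{n+1}(x,t)$ and $w'=\gamma_{n+1}(y,t)$ are distinct, but $c_n(x,t)=c_n(y,t)$. By (1), the points $x_t$ and $y_t$ lie in a common cell $a$, and $a\in Z(w,w')$. Cells are product sets, so $(\zeta_t(x),z_t(y))\in a$ as well. By Lemma 2, the corresponding term of $v_n$ is within $2^{-n}$ of $1$.

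The term with $t=\tau_n$, if present, is within $2$ of $1$. Hence
$$|v_n-(\tau_n-\tau_{n+1})|\le\big(\tfrac12+1+2\big)2^{-n}.$$
Together with (3), this proves the proposition. ∎

## 4. Proof of Theorem 1

### 4.1. The kernels as vectors

Let $t\in D_n$, $\gamma\in\Gamma_{n,t}$, $w\in\Gamma_{n+1,t}$ and $1\le k\le2^{9n}$. Define sequences $g_{n,t,\gamma}$ and $h_{n,t,\gamma,w,k}$ whose $M$-th components are the following functions of $y\in\Omega_M$:
$$g^M_{n,t,\gamma}(y)=\mathbf 1[\gamma_n(y,t)=\gamma]\,z_t(y)\qquad(M\ge n),$$
$$h^M_{n,t,\gamma,w,k}(y)=\mathbf 1[\gamma_n(y,t)=\gamma]\;\widehat\varphi_{w,\gamma_{n+1}(y,t)}(k)\;z_t(y)^k\qquad(M>n).$$
All other components are zero.

Each $M$-th component belongs to $\mathcal G_M$ and has norm at most $1$. For fixed $M$, only finitely many of them are nonzero. Let $G_M$ be their span, and let $\mathbf G$, $S$, $R_L$ be given by (P).

For $x\in\Omega_L$, define elements of $\mathbf G$ by
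$$U_n(x)=2^{-n}\sum_{t\in D_n}\overline{z_t(x)}\;g_{n,t,\gamma_n(x,t)}\qquad(L\ge n),$$
$$V_n(x)=2^{-n}\sum_{t\in D_n}\sum_{k=1}^{2^{9n}}\zeta_t(x)^k\;h_{n,t,\gamma_n(x,t),\gamma_{n+1}(x,t),k}\qquad(L>n).$$
By (2), their components are the functions $u_n(x,\cdot)$ and $v_n(x,\cdot)$. Proposition 3 therefore says that, for $L>n$,
$$E_n(x):=U_n(x)-U_{n+1}(x)-V_n(x)\quad\text{satisfies}\quad\|E_n(x)\|_{\mathbf G}\le8\cdot2^{-n}.\tag{4}$$

### 4.2. Averaged traces

Fix a free ultrafilter $\mathcal U$ on the integers $L\ge10$. For a bounded operator $T$ on $X$, put
$$\beta_n(T)=\lim_{L\to\mathcal U}\int_{\Omega_L}\big(R_LTS\,U_n(x)\big)(x)\,dx.$$
The integrand equals
$$2^{-n}\sum_{t\in D_n}\sum_{\gamma\in\Gamma_{n,t}}\overline{g^L_{n,t,\gamma}(x)}\;\big(R_LTSg_{n,t,\gamma}\big)(x),\tag{5}$$
so it is Borel. Its modulus is at most $2\|TSU_n(x)\|\le4\|T\|$. Thus $\beta_n$ is a well defined linear functional.

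**Lemma 4.**

1. *$\beta_n(I)=1$ for every $n$.*
2. *If $T$ is compact, then $\beta_n(T)\to0$ as $n\to\infty$.*
3. *For every bounded $T$,*
$$|\beta_n(T)-\beta_{n+1}(T)|\le2\sup_{L>n,\ x\in\Omega_L}\|TSE_n(x)\|.$$

*Proof.* (1) The index set in (5) is finite and independent of $L$. By (P1), when $T=I$ we may replace $R_LSg_{n,t,\gamma}$ by $g^L_{n,t,\gamma}$ without changing the limit. For each $t$ we have $\sum_\gamma|g^L_{n,t,\gamma}|^2=1$, and the claim follows.

(2) Let $\varepsilon>0$, and let $e_1,\dots,e_J$ be an $\varepsilon$-net for the image of the unit ball of $\mathbf G$ under $TS$. Assign to each vector $TSg_{n,t,\gamma}$ a point of the net within distance $\varepsilon$. Let $b_{j,t}(x)$ be the indicator of the event that $e_j$ is assigned to $TSg_{n,t,\gamma_n(x,t)}$. Then
$$\|TSU_n(x)\|\le\varepsilon+\sum_{j=1}^J\|e_j\|\,\Big|2^{-n}\sum_{t\in D_n}b_{j,t}(x)\overline{z_t(x)}\Big|.$$
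Each $b_{j,t}$ is $t$-predictable. So for fixed $j$ the functions $b_{j,t}\overline{z_t}$ are orthogonal in $L^2(\Omega_L)$, and they have norm at most $1$. It follows that
$$|\beta_n(T)|\le2\varepsilon+2\cdot2^{-n/2}\sum_j\|e_j\|.$$
Let $n\to\infty$, and then $\varepsilon\to0$.

(3) We have $U_n-U_{n+1}=E_n+V_n$. The contribution of $E_n$ is bounded as claimed, because $\|R_L\|\le2$. The contribution of $V_n$, before taking the limit, is
$$2^{-n}\sum_{t,\gamma,w,k}\int_{\Omega_L}\Big(\mathbf 1[\gamma_n(x,t)=\gamma,\ \gamma_{n+1}(x,t)=w]\,\zeta_t(x)^k\Big)\big(R_LTSh_{n,t,\gamma,w,k}\big)(x)\,dx.$$
The index set is finite and independent of $L$. In each integral, the first factor belongs to $\mathcal F_L$ and is bounded by $1$, while $TSh_{n,t,\gamma,w,k}$ is a fixed element of $X$. By (P2), each integral tends to $0$. ∎

Let $T$ be compact and put $Q=I-T$. By Lemma 4, $\beta_n(Q)\to1$. Telescoping gives
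$$1\le|\beta_{10}(Q)|+2\sum_{n\ge10}\ \sup_{L>n,\ x\in\Omega_L}\|QSE_n(x)\|.\tag{6}$$

### 4.3. The sequence $(f_k)$

Let $\mathcal B_n\subset\mathbf G$ consist of all the vectors $g_{n,\cdot}$, $g_{n+1,\cdot}$ and $h_{n,\cdot}$. Then $|\mathcal B_n|\le\exp(Cn2^n)$. Here and below $C\ge1$ denotes an absolute constant, which may change from line to line.

Divide $\mathbb T$ into $2^{20n}$ equal arcs. Call two points $x,x'$ of the disjoint union $\bigsqcup_{L>n}\Omega_L$ *equivalent* if both of the following hold:

- they have the same colours at levels $n$ and $n+1$;
- for each $t\in D_{n+1}$, the points $z_t(x),z_t(x')$ lie in a common arc, and so do $\zeta_t(x),\zeta_t(x')$.

There are at most $\exp(Cn2^n)$ equivalence classes.

If $x$ and $x'$ are equivalent, the same vectors of $\mathcal B_n$ occur in $E_n(x)$ and in $E_n(x')$. Since $|\zeta^k-\zeta'^k|\le k|\zeta-\zeta'|$ on $\mathbb T$, the difference $E_n(x)-E_n(x')$ is a linear combination of elements of $\mathcal B_n$ whose coefficients have absolute sum at most
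$$2\pi\,2^{-20n}\,(2+2^{18n})\le2^{-n}.$$

Choose one representative $x'$ in each class. Let $\mathcal Y_n$ consist of the corresponding vectors $E_n(x')$ together with the set $2^{-n}\mathcal B_n$. Then $|\mathcal Y_n|\le\exp(Cn2^n)$. By (4), every element of $\mathcal Y_n$ has norm at most $8\cdot2^{-n}$.

Put $\mu_n=\max_{e\in\mathcal Y_n}\|QSe\|$. By the above, the $n$-th supremum in (6) is at most $2\mu_n$. Also
$$|\beta_{10}(Q)|\le2\max_{e\in\mathcal B_{10}}\|QSe\|\le2^{11}\mu_{10}.$$
Hence
$$1\le2^{11}\mu_{10}+4\sum_{n\ge10}\mu_n.\tag{7}$$

Let $(f_k)$ list the vectors $32n^2Se$, for $e\in\mathcal Y_n$, in blocks of increasing $n$. This sequence does not depend on $T$. If $\sigma=\sup_k\|Qf_k\|$, then $\mu_n\le\sigma/(32n^2)$, and (7) gives
$$1\le\sigma\Big(\frac{2048}{3200}+\frac18\sum_{n\ge10}n^{-2}\Big)\le\sigma.$$

It remains to check the decay. If $f_k$ lies in block $n$, then $\|f_k\|\le512\,n^22^{-n}$ and $\log k\le Cn2^n$. The function $(\log s)^3/s$ decreases for $s\ge e^3$. So, for large $k$,
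$$\frac{(\log\log k)^3}{\log k}\ge\frac{(n\log2)^3}{Cn2^n}=\frac{(\log 2)^3}{C}\,n^22^{-n}.$$
This proves $(\star)$, and Theorem 1. ∎

## 5. Proof of Theorem A

### 5.1. Fourier preliminaries

This subsection is also used in Section 6. Let finite-dimensional spaces $G_L\subset\mathcal G_L$ be given.

Fix $L$ and write $\Omega_L=\mathbb T^d$ with $d=2^{L+1}$. Order the coordinates by increasing $t$, with $\zeta_t$ before $z_t$. The *leading entry* of $\alpha\in\mathbb Z^d\setminus\{0\}$ is its last nonzero entry. The definitions of $\mathcal G_L$ and $\mathcal F_L$ give the following two facts.

- If $g\in\mathcal G_L$ and $\widehat g(\alpha)\ne0$, then $\alpha\neq0$, and its leading entry is positive and belongs to a $z$-coordinate.
- If $F\in\mathcal F_L$ and $\widehat F(\alpha)\ne0$, then $\alpha\ne0$, and its leading entry is positive and belongs to a $\zeta$-coordinate.

Let $K=K_L$ be a product Fejér kernel on $\mathbb T^d$, with spectrum $\Lambda=\{-\Delta,\dots,\Delta\}^d$. It is nonnegative, has integral $1$, and $\widehat K$ is even. Since $G_L$ is finite-dimensional, we can take $\Delta$ so large that
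$$\|K*K*g-g\|_{L^1}\le L^{-1}\|g\|_\infty\qquad(g\in G_L).\tag{8}$$

### 5.2. Inner functions and localization

Let $X=H^\infty(O)$, with $O$ as in Theorem A. We regard $X$ as a subalgebra of $C(\beta O)$, where $\beta O$ is the Stone–Čech compactification.

**Lemma 5.** *For each $q\in O$ there are a probability measure $\nu$ on $\beta O$ and a function $\theta\in X$ such that*
$$\int f\,d\nu=f(q)\ \ (f\in X),\qquad\|\theta\|\le1,\qquad\theta(q)=0,\qquad|\theta|=1\ \ \nu\text{-a.e.}$$

For the disc one can simply work with boundary values on $\mathbb T$, taking harmonic measure at $q$ and a Möbius map. The general case is a standard extremal argument.

*Proof.* Choose $p\in O$ such that $X$ separates $p$ from $q$. Let $\rho>0$ be the norm of evaluation at $q$ on the subspace $\{f\in X:f(p)=0\}$. By Montel's theorem there is $h$ in this subspace with $\|h\|\le1$ and $h(q)=\rho$. The maximum principle gives $\rho<1$.

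By the Hahn–Banach and Riesz theorems, this functional is represented by a measure $\eta$ on $\beta O$ of total variation $\rho$. Since $\int h\,d\eta=\rho$, we have $h\eta=|\eta|$, and $|h|=1$ almost everywhere with respect to $|\eta|$.

Put $\nu=h\eta/\rho$. For $f\in X$, the product $fh$ vanishes at $p$, so $\int f\,d\nu=f(q)h(q)/\rho=f(q)$. Finally take $\theta=(h-\rho)/(1-\rho h)$. ∎

**Lemma 6.** *There are points $q_L\in O$ and functions $\psi_L\in X$ with the following property. If $f_M\in X$ and $\|f_M\|\le1$ for all $M$, then $f=\sum_M\psi_Mf_M$ converges locally uniformly, $\|f\|\le2$, and*
$$\int|f-f_L|\,d\nu\le6L^{-1/2}$$
*for every probability measure $\nu$ on $\beta O$ that represents evaluation at $q_L$.*

*Proof.* Take a nonconstant $h\in X$ of norm $1$, rotated so that $1\in\overline{h(O)}$. Then $\Phi=(1+h)/(1-h)$ is holomorphic and unbounded, and $\operatorname{Re}\Phi>0$.

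Put $\sigma_{10}=1$. Inductively choose $q_L$ with $|\Phi(q_L)|\ge L\sigma_L$, and put $\sigma_{L+1}=L|\Phi(q_L)|$. The numbers $\sigma_L$ increase to infinity. Define
$$r_L=\frac{\sigma_L}{\sigma_L+\Phi},\qquad\psi_L=r_{L+1}-r_L=\int_{\sigma_L}^{\sigma_{L+1}}\frac{\Phi}{(\sigma+\Phi)^2}\,d\sigma.$$
Since $|\sigma+\Phi|^2\ge\frac12(\sigma+|\Phi|)^2$, integration gives $\sum_M|\psi_M|\le2$, as well as
$$\sum_{M<L}|\psi_M|\le\frac{2\sigma_L}{\sigma_L+|\Phi|}\le2|r_L|,\qquad
\sum_{M>L}|\psi_M|\le\frac{2|\Phi|}{\sigma_{L+1}+|\Phi|}\le2|1-r_{L+1}|.$$
So the series for $f$ converges locally uniformly, and $\|f\|\le2$. Moreover $|1-\psi_L|\le|r_L|+|1-r_{L+1}|$. Therefore
$$|f-f_L|\le3\big(|r_L|+|1-r_{L+1}|\big)$$
on $O$, and by continuity on $\beta O$.

The reciprocals of $r_L$ and of $1-r_{L+1}$ have real part at least $1$. Hence $|r_L|^2\le\operatorname{Re}r_L$ and $|1-r_{L+1}|^2\le\operatorname{Re}(1-r_{L+1})$. It follows that
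$$\int|r_L|^2d\nu\le|r_L(q_L)|\le\frac1L,\qquad\int|1-r_{L+1}|^2d\nu\le|1-r_{L+1}(q_L)|\le\frac1L.$$
The Cauchy–Schwarz inequality completes the proof. ∎

### 5.3. Verification of (P)

Take $q_L,\psi_L$ from Lemma 6. Let $\nu_L,\theta_L$ be given by Lemma 5 at the point $q_L$. Then
$$\int\theta_L^kf\,d\nu_L=0\qquad(k\ge1,\ f\in X).\tag{9}$$
In particular, the powers $\theta_L^k$, $k\in\mathbb Z$, are orthonormal in $L^2(\nu_L)$.

Fix $L$ and use the notation of Section 5.1. Put
$$\lambda(\alpha)=\sum_{j=1}^d\alpha_j(2\Delta+1)^{j-1},\qquad\iota(\omega)=\big(\omega^{(2\Delta+1)^{j-1}}\big)_{j=1}^d\quad(\omega\in\mathbb T).$$
The map $\lambda$ is injective on $\Lambda$. For $\alpha\in\Lambda\setminus\{0\}$, the sign of $\lambda(\alpha)$ is the sign of the leading entry of $\alpha$.

So for $g\in G_L$, the function $(K*g)\circ\iota$ is an analytic polynomial, bounded by $\|g\|_\infty$ on $\mathbb T$ and hence on the closed disc. Substituting $\theta_L$ defines a contraction $A_L:G_L\to X$:
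$$A_Lg=\sum_{\alpha\in\Lambda}\widehat K(\alpha)\,\widehat g(\alpha)\,\theta_L^{\lambda(\alpha)}.$$

For $f\in X$, define the trigonometric polynomial
$$R_Lf(x)=\int K\big(x\cdot\iota(\theta_L)^{-1}\big)f\,d\nu_L=\sum_{\alpha\in\Lambda}\widehat K(\alpha)\,x^\alpha\int\theta_L^{-\lambda(\alpha)}f\,d\nu_L.$$
Orthonormality and the injectivity of $\lambda$ give
$$R_L1=1,\qquad R_LA_Lg=K*K*g.$$
Because $K\ge0$, the first identity implies $\|R_Lf\|_\infty\le\|f\|$. Fubini's theorem gives $\|R_Lf\|_{L^1(\Omega_L)}\le\|f\|_{L^1(\nu_L)}$.

For $g\in\mathbf G$, put
$$Sg=\sum_M\psi_M\,A_Mg^M.$$
By Lemma 6, $\|S\|\le2$. By Lemma 6 and (8),
$$\|R_LSg-g^L\|_{L^1}\le\|Sg-A_Lg^L\|_{L^1(\nu_L)}+\|K*K*g^L-g^L\|_{L^1}\le\big(6L^{-1/2}+L^{-1}\big)\|g\|.$$
This proves (P1).

If $F\in\mathcal F_L$ and $f\in X$, then
$$\int_{\Omega_L}F\cdot R_Lf\,dx=\sum_{\alpha\in\Lambda}\widehat K(\alpha)\,\widehat F(\alpha)\int\theta_L^{\lambda(\alpha)}f\,d\nu_L.$$
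Whenever $\alpha\in\Lambda$ and $\widehat F(\alpha)\ne0$, we have $\lambda(\alpha)\ge1$. So the sum vanishes by (9). This proves (P2).

Theorem A now follows from Theorem 1. ∎

## 6. Proof of Theorem B

Let $X=W^{\ell,\infty}(O)$, with complex scalars and the norm $\max_{|\kappa|\le\ell}\|\partial^\kappa f\|_\infty$. We verify (P) by letting the $z$-coordinates oscillate in one direction and the $\zeta$-coordinates in another.

Choose functions $\chi_L\in C_c^\infty(O)$ with pairwise disjoint supports and $0\le\chi_L\le1$. Choose them together with smooth probability densities $\varrho_L$ such that $\chi_L=1$ near $\operatorname{supp}\varrho_L$.

Fix $L$ and use the notation of Section 5.1. For $1\le j\le d$, let $\mathbf v_j\in\mathbb R^m$ be the first standard basis vector if the $j$-th coordinate is a $z$-coordinate, and the second if it is a $\zeta$-coordinate. For a large integer $N$, put
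$$\xi(\alpha)=\sum_{j=1}^d\alpha_jN^j\mathbf v_j,\qquad\iota(y)=\big(e^{iN^j\mathbf v_j\cdot y}\big)_{j=1}^d\quad(y\in\mathbb R^m).$$
Thus $\iota(y)^\alpha=e^{i\xi(\alpha)\cdot y}$. For fixed $\alpha\ne0$, as $N\to\infty$:

- $|\xi(\alpha)|\to\infty$;
- $\xi_2(\alpha)/\xi_1(\alpha)\to0$ if the leading entry of $\alpha$ belongs to a $z$-coordinate;
- $\xi_1(\alpha)/\xi_2(\alpha)\to0$ if it belongs to a $\zeta$-coordinate.

Below, $o(1)$ refers to $N\to\infty$, with $L$, $K$, $\chi_L$ and $\varrho_L$ fixed. For $g\in G_L$ and $f\in X$, define
$$A_Lg(y)=\chi_L(y)\sum_{\alpha\in\Lambda,\ \widehat g(\alpha)\neq0}\widehat K(\alpha)\,\widehat g(\alpha)\,\frac{e^{i\xi(\alpha)\cdot y}}{(i\xi_1(\alpha))^\ell},$$
$$R_Lf(x)=\int K\big(x\cdot\iota(y)^{-1}\big)\,\partial_1^\ell f(y)\,\varrho_L(y)\,dy.$$

**The norm of $A_L$.** By Leibniz's rule,
$$\partial_1^\ell A_Lg=\chi_L\cdot(K*g)\circ\iota+o(1)\|g\|_\infty$$
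uniformly. Every other derivative of $A_Lg$ of order at most $\ell$, including order $0$, is uniformly $o(1)\|g\|_\infty$. Hence $\|A_L\|\le1+o(1)$.

**The norm of $R_L$, and the composition.** By the Riemann–Lebesgue lemma, $\int e^{i\xi(\alpha)\cdot y}\varrho_L\,dy=o(1)$ for every fixed $\alpha\neq0$. Therefore
$$\int K\big(x\cdot\iota(y)^{-1}\big)\varrho_L(y)\,dy=1+o(1)$$
uniformly in $x$. Since $K\ge0$, this gives $\|R_L\|\le1+o(1)$.

Near $\operatorname{supp}\varrho_L$ we have exactly $\partial_1^\ell A_Lg=(K*g)\circ\iota$. Expanding both trigonometric polynomials and using the same lemma, we get
$$\|R_LA_Lg-K*K*g\|_\infty\le o(1)\|g\|_\infty.\tag{10}$$

**Annihilation.** Let $\alpha\in\Lambda$ have its leading entry in a $\zeta$-coordinate. Put
$$\vartheta(y)=\frac{\varrho_L(y)\,e^{i\xi(\alpha)\cdot y}}{i\xi_2(\alpha)}.$$
Then $\partial_2\vartheta=\varrho_Le^{i\xi(\alpha)\cdot y}+o(1)$ and $\partial_1\vartheta=o(1)$, both in $L^1$. Distributional derivatives commute, so
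$$\int\partial_1^\ell f\;\partial_2\vartheta\,dy=\int\partial_2\partial_1^{\ell-1}f\;\partial_1\vartheta\,dy.$$
It follows that $\big|\int\partial_1^\ell f\,e^{i\xi(\alpha)\cdot y}\varrho_L\,dy\big|\le o(1)\|f\|$. Hence, for $F\in\mathcal F_L$,
$$\Big|\int F\cdot R_Lf\,dx\Big|=\Big|\sum_{\alpha\in\Lambda}\widehat K(\alpha)\widehat F(\alpha)\int\partial_1^\ell f\,e^{i\xi(\alpha)\cdot y}\varrho_L\,dy\Big|\le o(1)\|F\|_\infty\|f\|.\tag{11}$$

**Conclusion.** For each $L$, choose $N$ so large that $\|A_L\|\le2$, $\|R_L\|\le2$, and the factors $o(1)$ in (10) and (11) are at most $1/L$. Put $Sg=\sum_LA_Lg^L$.

The summands have disjoint supports. So the partial sums, and their derivatives of order at most $\ell$, converge pointwise and boundedly, hence also as distributions. Thus $Sg\in X$ and $\|S\|\le2$. Moreover $R_LSg=R_LA_Lg^L$. Now (8) and (10) give (P1), and (11) gives (P2). By Theorem 1, $X$ satisfies $(\star)$.

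For $\mathrm{Lip}_0(\mathbb R^m)$, take $\ell=1$, use the equivalent norm $\max_j\|\partial_jf\|_\infty$, and choose the supports of the $\chi_L$ away from the origin. The estimates for $R_L$ involve only derivatives of order exactly $\ell$, so the proof is unchanged. Property $(\star)$ is preserved under equivalent renorming, after rescaling the sequence.

Finally, each of these complex spaces is the complexification of the corresponding real space, and the complexification of a compact operator is compact. The real and imaginary parts of the $f_k$, interlaced and multiplied by a constant, therefore give $(\star)$ for real scalars. ∎

## 7. Proof of Corollary C

Let $A$ be the disc algebra. By the F. and M. Riesz theorem,
$$A^*=L^1/H^1_0\oplus_1M_s,$$
where $M_s$ is the space of singular measures on $\mathbb T$; see [15]. Hence $H^\infty=(L^1/H^1_0)^*$ is complemented in $A^{**}$. The AP passes to complemented subspaces, so $A^{**}$ fails it by Theorem A.

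Heinrich proved that a Banach space has the UAP if and only if its dual does; see [11]. The UAP implies the AP. The spaces $A^{**}$ and $(L^1/H_0^1)^*$ fail the AP. By Theorem B, so does $\mathrm{Lip}_0(\mathbb R^2)$, which is the dual of the Lipschitz-free space over $\mathbb R^2$. The remaining assertions follow. ∎
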